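\documentclass[preprint]{elsarticle}

\usepackage{hyperref}
\usepackage{amssymb,amsmath,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newdefinition{ex}[thm]{Example}
\newproof{pf}{Proof}
\newproof{pfneg}{Proof of Proposition \ref{prop:neg}}
\newproof{pfsim}{Proof of Proposition \ref{prop:sim}}

\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ce}{\mathcal{E}}

\begin{document}

\begin{frontmatter}

\title{Parking Schemes and a Counterexample to Ullman's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \emph{parking scheme}, or open-address hashing scheme, is a probability distribution on the $M!$ orders in which a car can inspect $M$ spaces. Each car draws its order independently and takes the first empty space. Ullman conjectured in 1972 that the uniform distribution minimizes the expected number of inspections made by the first $N$ cars, for all $M$ and $N$. Yao proved an asymptotic form of this conjecture when $N/M$ tends to a limit less than $1$. We show that the conjecture itself is false. In fact, there is a constant $c>0$ such that for every large $M$, some scheme fills all the spaces with at least $c$ fewer expected inspections per car than the uniform scheme. We also obtain counterexamples whenever $M-N$ is at most a small power of $M$. The proof uses the classical formula for uniform probing to keep exact account of the cost of a search.
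\end{abstract}

\end{frontmatter}

\section{Introduction}\label{sec1}

Konheim and Weiss \cite{k-w} introduced parking as a model for the insertion of keys into a hash table. In the circular form of their model, each car drives around the circle from a preferred space and stops at the first empty space that it meets. If there are $n$ cars and $n+1$ spaces, then the sequences of preferences that leave the last space empty are the \emph{parking functions}. Pollak (see \cite{riordan}) observed that the $n+1$ rotations of any sequence leave $n+1$ different spaces empty, so that there are $(n+1)^{n-1}$ parking functions. Stanley and Wang \cite{s-w} base their study of $(r,k)$-parking functions, and of a dual notion, on the same principle: a quantity that is hard to find for one configuration may have a known total over a rotation class. We will consider the question of how the cars ought to search.

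A \emph{parking scheme} on $M$ spaces is a probability distribution on the $M!$ orderings of the spaces. The cars arrive one at a time. Each draws an ordering from this distribution, independently of the other cars, inspects the spaces in that order, and parks in the first empty one. An inspection is called a \emph{probe}. For $1\leq N\leq M$, let $C_N$ denote the expected total number of probes made by the first $N$ cars, divided by $N$. In the language of hashing, this is Ullman's model of open addressing \cite{ullman}, and $C_N$ is the expected cost of retrieving a key from a table that holds $N$ keys.

The \emph{uniform} scheme gives probability $1/M!$ to every ordering. Its analysis goes back to Peterson \cite{peterson} and rests on the following classical fact. We include a circular proof, since all our computations start from this formula.

\begin{prop}\label{prop:circle}
If $j\geq 1$ of $\ell$ spaces are empty and the spaces are probed in uniformly random order, then the expected number of probes needed to find an empty one is $(\ell+1)/(j+1)$.
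\end{prop}

\begin{pf}
Adjoin one more empty space, and put the $\ell+1$ spaces in a uniformly random circular order. Reading around the circle from the new space gives a uniformly random ordering of the old ones. For each of the $j+1$ empty spaces, record the number of steps to the next empty space. These $j+1$ numbers are identically distributed and their sum is $\ell+1$.
\qed
\end{pf}

Hence the value of $C_N$ for the uniform scheme is
\begin{equation}\label{eq:U}
U_N=\frac1N\sum_{j=M-N+1}^{M}\frac{M+1}{j+1}=\frac{M+1}{N}\,(H_{M+1}-H_{M+1-N}),
\end{equation}
where $H_k=1+\frac12+\cdots+\frac1k$. In particular $U_M=\log M+\gamma-1+o(1)$, where $\gamma$ is Euler's constant.

Ullman \cite{ullman} showed that a scheme can do better than the uniform one for a particular car, but only by doing worse for some earlier car. He conjectured that the loss is never made up, that is,
\begin{equation}\label{eq:ullman}
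C_N\geq U_N\quad\text{for every parking scheme and all } N\leq M.
\end{equation}
Knuth \cite[\S6.4]{knuth} discusses this problem and calls \eqref{eq:ullman} the strong form of Ullman's conjecture. Following work of Ajtai, Koml\'os and Szemer\'edi \cite{aks} on a restricted class of schemes, Yao \cite{yao} proved an asymptotic form: for fixed $0<\alpha<1$ and $N=\alpha M$, every scheme satisfies
$$ C_N\geq \frac1\alpha\log\frac{1}{1-\alpha}-o(1)=U_N-o(1)\qquad (M\to\infty). $$

More recently, Farach-Colton, Krapivin and Kuszmaul \cite{fkk} disproved a different conjecture, due to Yao, by constructing a scheme in which the \emph{last} of the $N$ cars is much faster than in the uniform scheme. They also lowered the average cost, but by allowing a car to pass an empty space, which takes one outside Ullman's model. There are also recent upper bounds for quadratic probing \cite{hu} and for other schemes with fixed offsets \cite{gpw}. As far as we know, \eqref{eq:ullman} has remained open. Our main result is that it is false.

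\begin{thm}\label{thm:main}
There are constants $c,\kappa>0$ and $M_0$ with the following property. For all integers $M\geq M_0$ and $0\leq d\leq M^\kappa$, there is a parking scheme on $M$ spaces such that
$$ C_N\leq U_N-\frac{c}{(d+1)^2}\qquad\text{for all } M-d\leq N\leq M. $$
\end{thm}

\noindent{\bf A special case.} Taking $d=0$ gives $C_M\leq U_M-c$ for every large $M$. Thus for a full table even the asymptotic inequality $C_N\geq U_N-o(1)$ fails.

\medskip
To see where a saving can come from, suppose that a car has probed a fraction $y$ of the spaces without success, at a time when $j$ spaces are empty. By Proposition~\ref{prop:circle}, avoiding those spaces for the rest of its search saves the car $yM/(j+1)$ probes. The same knowledge would be worth more later, when $j$ is smaller. We therefore let the car give up and park in an extra space, a \emph{flag}, that indicates where it has looked. A later car that finds the flag occupied looks elsewhere.

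There are two obstacles. A car cannot read an empty flag without occupying it, and all cars must draw their orderings from the same distribution, so that none of them knows the time. In Section~\ref{sec2} we set up a way of measuring a search against the uniform one. In Section~\ref{sec3} we deal with the first obstacle in an idealized lot whose cars are told the time. Here the spaces are divided into blocks that can be rotated, and averaging over a rotation class removes a term that would otherwise hide the saving. In Section~\ref{sec4} we deal with the second obstacle by adjoining a short row of spaces that acts as a clock. The use of small reserved areas, which a car reaches only after failing elsewhere, is reminiscent of the funnel hashing of \cite{fkk}.

\section{The excess of a search}\label{sec2}

In this section we use Proposition~\ref{prop:circle} to assign a value to each empty space. Consider a set of $n$ spaces, called the \emph{main lot}. A \emph{search} probes a list of spaces of the main lot in order. It \emph{succeeds} if it meets an empty space, in which case it stops and fills that space. Otherwise it \emph{fails}. If $j$ spaces are empty when the search begins, then its \emph{excess} is the number of probes that it makes, diminished by $(n+1)/(j+1)$ if it succeeds. Hence for any sequence of searches that fills an initially empty main lot,
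\begin{equation}\label{eq:tele}
\text{number of probes}\ =\ \sum_{j=1}^n\frac{n+1}{j+1}\ +\ \text{sum of the excesses}.
\end{equation}
When $j\geq1$, a search of the whole main lot in uniformly random order has expected excess $0$, wherever the empty spaces may be. The next lemma gives the price of stopping early. By a \emph{$\theta$-sample} we mean a list that contains each space of the main lot independently with probability $\theta$, arranged in uniformly random order.

\begin{lem}\label{lem:sample}
If $j\geq 0$ spaces are empty, then the search of a $\theta$-sample fails with probability $(1-\theta)^j$, and its expected excess is at most $n\theta(1-\theta)^j/(j+1)$.
\end{lem}

\begin{pf}
The first assertion is clear, and so is the second when $j=0$. Let $j\geq1$, let $\ell$ be the length of the list, and let $\chi$ be the indicator of failure. Append the other $n-\ell$ spaces in random order. The result is a uniformly random ordering of the main lot, so two applications of Proposition~\ref{prop:circle} give
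$$ \frac{n+1}{j+1}=\E(\text{probes in the sample})+\E\left(\chi\,\frac{n-\ell+1}{j+1}\right). $$
Thus the expected excess is $\E(\chi\ell)/(j+1)=(n-j)\theta(1-\theta)^j/(j+1)$.
\qed
\end{pf}

We next describe the \emph{ideal lot}, which represents a main lot with very few empty spaces, divided into $K\geq2$ equal blocks. Put $p=1/K$. The ideal lot contains finitely many numbered \emph{vacancies}, each with a \emph{label} in $\zz_K=\zz/K\zz$ that names its block. Initially the labels are independent and uniform. We write $J$ for the current number of vacancies.

A search of the ideal lot is specified by a set $I\subseteq\zz_K$ and a \emph{depth} $z\in(0,1]$. Every vacancy with label in $I$ receives a new independent uniform \emph{mark} in $[0,1]$. If some mark is at most $z$, then the search succeeds, the vacancy with the least mark is removed, and this mark is the \emph{stopping point} $\tau$. Otherwise the search fails and $\tau=z$. The excess is $p|I|\tau$, diminished by $1/(J+1)$ in case of success, where $J$ is the number of vacancies before the search. Thus excess is now measured in units of $n$ probes.

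The \emph{history} consists of the initial number of vacancies, any auxiliary random choices made so far (these being independent of the labels and marks), and, for each past search, its set, its depth, its stopping point and the number of the vacancy removed, if any. The set and depth of the next search may depend on the history.

\begin{lem}\label{lem:post}
Given the history, the labels of the remaining vacancies are independent with a common distribution $(w_i)_{i\in\zz_K}$. Here $w_i$ is proportional to the product of $1-\tau$ over all past searches whose set contains $i$. The conditional expected excess of a search with set $I$ and depth $z$ is
\begin{equation}\label{eq:excess}
p|I|\int_0^z(1-Wt)^J\,dt-\frac{1-(1-Wz)^J}{J+1},\qquad\text{where } W=\sum_{i\in I}w_i.
\end{equation}
\end{lem}

\begin{pf}
We use induction on the number of searches. Suppose that a search with set $I$ stops at $\tau$ and removes a specified vacancy, or none. For each remaining vacancy, this says only that it does not have both a label in $I$ and a mark at most $\tau$. These conditions concern the vacancies separately, so independence is preserved. By Bayes' rule, $w_i$ is multiplied by $1-\tau$ for $i\in I$, and the weights are then normalized.

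For $t\leq z$, the probability that no mark is at most $t$ is $(1-Wt)^J$. This gives both $\E\tau$ and the probability of success, and \eqref{eq:excess} follows. (When $J=0$ the weights are irrelevant, and we read $0^0$ as $1$.)
\qed
\end{pf}

We will use three kinds of search. An \emph{ordinary} search has $I=\zz_K$ and depth $1$. When $J\geq1$ it has expected excess $0$ and does not change the weights. A search with $I=\{i\}$ and depth $z$ has expected excess $g(w_i)$, where
\begin{equation}\label{eq:g}
g(w)=p\int_0^z(1-wt)^J\,dt-\frac{1-(1-wz)^J}{J+1}.
\end{equation}
In particular,
\begin{equation}\label{eq:gp}
g(p)=\frac{pz(1-pz)^J}{J+1}.
\end{equation}
Finally, if $w_i<1$ then a search with $I=\zz_K\setminus\{i\}$ and depth $1$ has expected excess
\begin{equation}\label{eq:skip}
\frac{(1-p)(1-w_i^{J+1})}{(1-w_i)(J+1)}-\frac{1-w_i^J}{J+1}
\ \leq\ \frac{1}{J+1}\left(\frac{w_i-p}{1-w_i}+w_i^J\right).
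\end{equation}

\begin{ex}
Let the first search have $I=\{i\}$ and depth $z$, and put $y=pz$. By \eqref{eq:gp}, its expected excess is $y/(J+1)$ times its probability of failure. If it fails, then $1-w_i$ becomes $(1-p)/(1-y)$. Now let ordinary searches reduce the number of vacancies to $J'$, and then search all blocks but the $i$th. By \eqref{eq:skip}, the expected excess is at most $(-y+p^{J'})/(J'+1)$. Apart from the exponentially small term $p^{J'}$, we have paid $y/(J+1)$ and recovered $y/(J'+1)$.
\end{ex}

\section{A procedure with negative excess}\label{sec3}

We now turn the above example into a procedure in which the cars learn about the past only by finding a space occupied. Let $b$ be a large integer, and set
\begin{equation}\label{eq:par}
a=b^5,\quad K=b^6,\quad u=b^{20},\quad m=b^{22},\quad \mu=b^{39},\quad z=b^{-16}.
\end{equation}
Note that $pz=1/m$ and $\mu=u^2/b$. All constants implied by $O(\cdot)$ are absolute.

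Adjoin to the ideal lot $K$ spaces called \emph{flags}, indexed by $\zz_K$ and initially empty. A probe of a flag contributes nothing to the excess. There are three kinds of car.
\begin{itemize}
\item An \emph{ordinary car} makes an ordinary search.
\item A \emph{scout} chooses $i\in\zz_K$ uniformly and searches block $i$ to depth $z$. If the search fails, it probes flag $i$ and parks there if possible.
\item A \emph{follower} chooses $i\in\zz_K$ uniformly, probes flag $i$, and parks there if possible. If the flag is occupied, it searches $\zz_K\setminus\{i\}$ to depth $1$.
\end{itemize}
A car that has not parked after these steps leaves.

Let $Y_0,\dots,Y_4$ be independent Poisson random variables with means
$$ a_0=\mu,\quad a_1=\mu-m,\quad a_2=a,\quad a_3=m-u,\quad a_4=a. $$
The \emph{timed procedure} starts with $Y_0$ vacancies and has four phases. These consist of $Y_1$ ordinary cars, $Y_2$ scouts, $Y_3$ ordinary cars and $Y_4$ followers, in that order. Thus the scouts meet about $m$ vacancies and the followers about $u$. Let $\ce$ denote the expected sum of the excesses of all the searches.

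\begin{prop}\label{prop:neg}
For all sufficiently large $b$ we have
$$ \ce\leq-\frac{b^{-38}}{4000}. $$
Moreover, with probability $1-O(e^{-b/400})$ at least $u/2$ vacancies remain at the end of the timed procedure.
\end{prop}

For the proof we include $Y_0,\dots,Y_4$ in the history from the start. The set $F$ of occupied flags is determined by the history. At any moment, let $\alpha_i$ be the sum of the stopping points of the past scouts that chose $i$. Let $\beta_i$ be the corresponding sum for the past followers that chose $i$ and made a search. Write $\bar\alpha$ and $\bar\beta$ for the averages of these numbers over $i\in\zz_K$.

By Lemma~\ref{lem:post}, up to normalization a scout that chose $i$ multiplies $w_i$ by $1-\tau$, and a searching follower that chose $i$ divides $w_i$ by $1-\tau$. Hence if $\sum_i(\alpha_i+\beta_i)\leq\delta\leq\frac12$, then $w_i$ is proportional to $1-\alpha_i+\beta_i+O(\delta^2)$, and so
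\begin{equation}\label{eq:w}
w_i=p\left(1-(\alpha_i-\bar\alpha)+(\beta_i-\bar\beta)+O(\delta^2)\right).
\end{equation}

Call a run of the procedure \emph{good} if it has the following properties.
\begin{enumerate}[label={\bfseries\Roman*.},leftmargin=*]
\item $|Y_s-a_s|\leq u/10$ for $s=0,1,3$, and $a/2\leq Y_s\leq 2a$ for $s=2,4$.
\item At least $a/500$ flags are occupied at the end of phase 2.
\item Every search made by a follower has stopping point at most $b/u$.
\end{enumerate}
For large $b$, Property I implies that
\begin{equation}\label{eq:J}
\tfrac12m\leq J\leq 2m\ \text{ in phase 2},\qquad \tfrac12u\leq J\leq 2u\ \text{ in phase 4 and at the end}.
\end{equation}
If Property I holds and Property III has not yet been violated, then
\begin{equation}\label{eq:ab}
\sum_i\alpha_i\leq 2az=2b^{-11},\qquad \sum_i\beta_i\leq \frac{2ab}{u}=2b^{-14}.
\end{equation}
In that case \eqref{eq:w} holds with $\delta=4b^{-11}$, and in particular $w_i\leq 2p$ for all $i$.

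\begin{lem}\label{lem:good}
A run is good with probability $1-O(e^{-b/400})$.
\end{lem}

\begin{pf}
A Poisson variable $Y$ with mean $\lambda$ satisfies the standard bound
$$ \pp(|Y-\lambda|>x)\leq 2\exp\left(-\frac{x^2}{2(\lambda+x)}\right). $$
For $s=0,1,3$ take $x=u/10$ and note that $a_s+x\leq 2u^2/b$. For $s=2,4$ take $x=a/2$. We find that Property I fails with probability $O(e^{-b/400})$. From now on fix values of $Y_0,\dots,Y_4$ that satisfy it.

Given the history, a scout chooses an empty flag with probability at least $1-2a/K=1-2/b$. Its search then fails with probability $(1-w_iz)^J\geq(1-2/m)^{2m}$. Since $e^{-4}>1/60$, for large $b$ each scout occupies a new flag with conditional probability at least $1/60$. There are at least $a/2$ scouts, so by comparison with a binomial variable, the probability that Property II fails is exponentially small in $a=b^5$.

Suppose that no earlier follower has violated Property III. Then $1-w_i\geq\frac12$ for all $i$, so the next follower violates it with conditional probability at most $(1-b/(2u))^{u/2}\leq e^{-b/4}$. Hence Property III fails with probability at most $2ae^{-b/4}$.
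\qed
\end{pf}

\begin{pfneg}
The second assertion follows from Lemma~\ref{lem:good} and \eqref{eq:J}. For the first, associate with each car its conditional expected excess $\eta$, given the history before it chooses a block. Then $\ce=\E\sum\eta$, the sum being over all cars, and $|\eta|\leq1$ always. We bound each $\eta$ on a good run.

\smallskip
\emph{Ordinary cars.} By \eqref{eq:J} we have $J\geq1$ throughout, so $\eta=0$.

\smallskip
\emph{Scouts.} Here $\eta=p\sum_i g(w_i)$. This is an average over the $K$ rotations of the blocks, and the total $\sum_i(w_i-p)$ is $0$ whatever the history. Thus the linear term of the Taylor expansion of $g$ at $p$ contributes nothing. Since $J\leq 2m$ and $pz=1/m$, equation \eqref{eq:g} gives
$$ 0\leq g''(w)\leq pJ^2z^3+Jz^2\leq 6mz^2=\frac{6K^2}{m}\qquad(0\leq w\leq1). $$
By \eqref{eq:gp} and \eqref{eq:J} we have $g(p)\leq 2/m^2$, and by \eqref{eq:w} we have $w_i-p=O(p\delta)$. Therefore
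$$ \eta\leq\frac{2}{m^2}+O\left(\frac{\delta^2}{m}\right)=O(b^{-44}). $$
There are at most $2a$ scouts, so together they contribute at most $O(b^{-39})$.

\smallskip
\emph{Followers.} A follower that chooses an empty flag makes no search. Hence by \eqref{eq:skip},
$$ \eta\leq\frac{p}{J+1}\sum_{i\in F}\left(\frac{w_i-p}{1-w_i}+w_i^J\right). $$
We have $|F|\leq 4a$ and $w_i^J\leq 2^{-u/2}$. Replacing the denominator $1-w_i$ by $1-p$ changes each term by $O(p^2\delta^2)$. Thus \eqref{eq:w} gives
\begin{equation}\label{eq:fol}
\eta\leq\frac{p^2}{(1-p)(J+1)}\left(-\sum_{i\in F}\alpha_i+|F|\,\bar\alpha+\sum_{i\in F}\beta_i+O(a\delta^2)\right).
\end{equation}
If flag $i$ was occupied by a scout, then that scout's search failed, so $\alpha_i\geq z$. By Property II,
$$ \sum_{i\in F}\alpha_i\geq\frac{az}{500}=\frac{b^{-11}}{500}. $$
By \eqref{eq:ab}, the other three terms in the parentheses in \eqref{eq:fol} are at most $8b^{-12}$, $2b^{-14}$ and $O(b^{-17})$, respectively. For large $b$ the whole expression in parentheses is therefore at most $-b^{-11}/600$. Since $p^2=b^{-12}$ and $J+1\leq\frac52 b^{20}$, we get $\eta\leq-b^{-43}/1500$. There are at least $a/2$ followers, so together they contribute at most $-b^{-38}/3000$.

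\smallskip
We have shown that $\sum\eta\leq-b^{-38}/3000+O(b^{-39})$ on every good run. On any run, $|\sum\eta|\leq Y_1+\cdots+Y_4$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:good}, the runs that are not good contribute $O(\mu e^{-b/800})$ to $\ce$. This gives the stated bound for large $b$.
\qed
\end{pfneg}

\section{A relation between the timed procedure and parking schemes}\label{sec4}

In this section we construct a single distribution on orderings that imitates the timed procedure. Keep the parameters \eqref{eq:par}, and put
$$ \varepsilon=M^{-1/15},\qquad \theta=\varepsilon^5,\qquad q=1-\theta,\qquad \nu_s=\varepsilon^{5-s}\quad(1\leq s\leq4). $$
We write $O^*(X)$ for a quantity whose absolute value is at most $b^{A}X$, where $A$ is an absolute constant. We assume that $b$ is large and that $b\leq M^\kappa$. The absolute constant $\kappa>0$ is taken so small that $8\mu\leq1/\varepsilon$, and that each of the finitely many terms $O^*(\varepsilon^{1/4})$ below is at most $b^{-39}$.

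Let $T_1$ be the least integer with $q^{T_1}\leq\mu\theta$, and put
$$ T_{s+1}=T_s+\lceil a_s/\nu_s\rceil\qquad(1\leq s\leq 4). $$
Choose $S$ with $T_5\leq S<T_5+K$ so that $n=M-S-K$ is divisible by $K$. We have
\begin{equation}\label{eq:sizes}
T_5-T_1=O^*(\varepsilon/\theta),\qquad S+K=O^*(M^{1/3}\log M).
\end{equation}
Divide the $M$ spaces into a main lot of $n$ spaces, $K$ flags, and a row of $S$ spaces called the \emph{queue}. Divide the main lot into $K$ equal blocks. The blocks and the flags are indexed by $\zz_K$. The flags and the queue together form the \emph{annex}.

To each phase of the timed procedure there corresponds a \emph{rule}, which is a random list of spaces. In rules 2 and 4, the index $i\in\zz_K$ is chosen uniformly.
\begin{itemize}
\item Rules 1 and 3: the main lot, in uniformly random order.
\item Rule 2: the first $\lceil zn/K\rceil$ spaces in a uniformly random ordering of block $i$, followed by flag $i$.
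\item Rule 4: flag $i$, followed by the spaces of the main lot outside block $i$ in uniformly random order.
\end{itemize}

We can now define the scheme. A car has \emph{type} $s\in\{1,2,3,4\}$ with probability $\nu_s$, and otherwise it has type $0$. It forms a list from the following parts, all random choices being independent:
\begin{enumerate}[label=(\alph*)]
\item a $\theta$-sample of the main lot;
\item if its type is $s\neq0$, the first $T_s$ spaces of the queue in order, followed by rule $s$;
\item the whole queue in order, followed by all the flags;
\item the main lot in uniformly random order.
\end{enumerate}
Deleting all but the first occurrence of each space gives an ordering of the $M$ spaces, so this is a parking scheme. The deletions do not change where a car parks and can only decrease its number of probes. For upper bounds we may therefore count the probes in the main lot as if no deletions had been made.

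\begin{prop}\label{prop:sim}
If $b$ is sufficiently large and $b\leq M^\kappa$, then this scheme satisfies
$$ NC_N\leq NU_N+M\left(\ce+O(b^{-39})\right)\qquad\text{for all } M-\tfrac12u\leq N\leq M. $$
\end{prop}

Theorem~\ref{thm:main} follows from Propositions~\ref{prop:neg} and~\ref{prop:sim}. Indeed, together they give an absolute constant $b_0$ such that $C_N\leq U_N-b^{-38}/5000$ whenever $b_0\leq b\leq M^\kappa$ and $M-N\leq b^{20}/2$. Given $d\leq M^\kappa$, take $b=\max\{b_0,\lceil(2d)^{1/20}\rceil\}$. Then $b\leq M^\kappa$ for large $M$, and $b^{38}=O((d+1)^2)$.

\medskip
To prove Proposition~\ref{prop:sim}, we first follow the scheme up to the moment when the rules can come into play (Lemma~\ref{lem:thin}), and then compare the rules with the timed procedure (Lemma~\ref{lem:couple}).

Say that a car \emph{overflows} if it does not park in part (a). Number the overflow cars $1,2,\dots$ in order of arrival. Their types may be taken from an infinite sequence of independent types, independent of all other choices. The occupied spaces of the queue always form an initial segment, and the first $T_1$ overflow cars all park in the queue.

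Let $J_t$ be the number of empty spaces in the main lot when the $t$th overflow car arrives, and put $J^*=J_{T_1}$. Every space of the annex is eventually filled by an overflow car, and at most $J^*$ overflow cars park in the main lot. Hence the number $R$ of overflow cars among all $M$ cars satisfies
\begin{equation}\label{eq:R}
T_5\leq R\leq T_5+2K+J^*.
\end{equation}

\begin{lem}\label{lem:thin}
For $1\leq t\leq T_1$ we have
\begin{equation}\label{eq:inv}
\E\,\frac{1}{J_t+1}\leq 2\theta q^{-t}+\frac2n.
\end{equation}
Moreover $\E\big((J^*)^2\big)=O(\mu^2)$, and the total variation distance between $J^*$ and a Poisson variable with mean $\mu$ is $O(\varepsilon)$.
\end{lem}

\begin{pf}
Up to the $T_1$th overflow, a car that meets $k$ empty spaces in the main lot fills one with probability $1-q^k$, and otherwise overflows and leaves $k$ unchanged. Put $P_t(j)=\pp(J_t=j)$. Summing over the values of $k$ at the first $t-1$ overflows, we get
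\begin{align*}
P_t(j)&=q^j\,h_{t-1}(q^j,q^{j+1},\dots,q^n)\prod_{k=j+1}^n(1-q^k)\\
&=q^{jt}\prod_{k=1}^{n-j}\frac{1-q^{t-1+k}}{1-q^k}\prod_{k=j+1}^n(1-q^k).
\end{align*}
Here $h_{t-1}$ is the complete symmetric function, and we have used its principal specialization \cite[\S7.8]{ec2}. Thus for $0\leq j<n$,
\begin{equation}\label{eq:ratio}
\frac{P_t(j+1)}{P_t(j)}=\frac{q^t}{1-q^{j+1}}\cdot\frac{1-q^{n-j}}{1-q^{n-j+t-1}}.
\end{equation}
The last factor is at most $1$, and for $j\leq n/2$ it is at least $1-q^{n/2}\geq1-\theta\geq\frac12$. Since $1-q^{j+1}\leq(j+1)\theta$, we obtain
$$ \frac{P_t(j)}{j+1}\leq 2\theta q^{-t}P_t(j+1)\qquad(j\leq n/2). $$
Summing over these $j$, and using $1/(j+1)\leq2/n$ for the others, gives \eqref{eq:inv}.

Now let $t=T_1$, so that $q\mu\theta<q^t\leq\mu\theta$. If $j\geq4\mu$ then $1-q^{j+1}\geq2\mu\theta$, and the ratio \eqref{eq:ratio} is at most $\frac12$. This proves the bound on the second moment. As $1/\varepsilon\geq 8\mu$, it also shows that $\pp(J^*>1/\varepsilon)=O(\varepsilon)$, and the same is true of the Poisson variable.

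For $j<1/\varepsilon$, the ratio \eqref{eq:ratio} equals $\frac{\mu}{j+1}(1+O(\varepsilon^4))$. Hence
$$ P_t(j)=P_t(0)\,\frac{\mu^j}{j!}\left(1+O(\varepsilon^3)\right)\qquad(j\leq1/\varepsilon). $$
Summing over these $j$ gives $P_t(0)=e^{-\mu}(1+O(\varepsilon))$, and the last assertion follows.
\qed
\end{pf}

Call a car \emph{active} if it reaches the rule in part (b) of its list. Let $X$ be the sum of the excesses of the searches made within the rules by all active cars. Let $\mathcal{A}$ be the event that at least $u/2$ spaces of the main lot are empty at the moment when the annex becomes full.

\begin{lem}\label{lem:couple}
We have
$$ \E X=n\left(\ce+O^*(\varepsilon^{1/4})\right),\qquad \pp(\mathcal{A})\geq1-O(e^{-b/400})-O^*(\varepsilon^{1/2}). $$
\end{lem}

\begin{pf}
Put $D=\lceil\varepsilon^{-1/2}\rceil$. For $1\leq s\leq4$, let $Y'_s$ be the number of indices $t\in(T_s,T_{s+1}]$ that have type $s$ in our infinite sequence of types. The $Y'_s$ are binomial variables, independent of each other and of the state of the main lot at the $T_1$th overflow. By the usual Poisson approximation, the total variation distance between $Y'_s$ and $Y_s$ is $O^*(\nu_s)=O^*(\varepsilon)$.

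Call an index of type $s\neq0$ \emph{stray} if it lies in $(T_s,T_s+D]$ or in $(T_{s+1},T_5+D]$. Let $\mathcal{B}$ be the event that the following three conditions hold.
\begin{enumerate}[label=(\roman*)]
\item There is no stray index.
\item $Y'_1+\cdots+Y'_4\leq D$ and $J^*+2K\leq D$.
\item No car parks in part (a) between the $T_1$th and the $T_5$th overflow.
\end{enumerate}
Since $\nu_s/\nu_{s+1}=\varepsilon$, the expected number of stray indices is at most
$$ \sum_{s=1}^4\nu_s\,(2D+T_5-T_{s+1})=O^*(\varepsilon^{1/2}). $$
Condition (ii) fails with probability $O^*(\varepsilon^{1/2})$ by Markov's inequality. For $T_1\leq t<T_5$, the car that follows the $t$th overflow car parks in part (a) with conditional probability at most $\theta J^*$. By \eqref{eq:sizes}, condition (iii) therefore fails with probability $O^*(\varepsilon)$. Thus $\pp(\mathcal{B})=1-O^*(\varepsilon^{1/2})$.

\smallskip
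\emph{The active cars.} We claim that on $\mathcal{B}$ the active cars are exactly those counted by $Y'_1,\dots,Y'_4$. Let the $t$th overflow car have type $s\neq0$. If $t\leq T_s$, then it finds one of the first $T_s$ spaces of the queue empty and is not active. If $t>T_s$, then (i), (ii) and \eqref{eq:R} show that $T_s+D<t\leq T_{s+1}$. In particular there are at most $D$ active cars. Since $t\leq S$, every earlier overflow car that was not active has parked in the queue. Hence at least $t-1-D\geq T_s$ spaces of the queue are occupied, and the car is active. This proves the claim.

It follows that on $\mathcal{B}$, the only changes to the main lot and the flags between the $T_1$th and the $T_5$th overflow are made by $Y'_1$ applications of rule 1, then $Y'_2$ applications of rule 2, and so on. No car is active afterwards.

\smallskip
\emph{The coupling.} Apply this sequence of rules to the state at the $T_1$th overflow. We couple the result with the timed procedure, and in doing so we may assume (ii). By Lemma~\ref{lem:thin}, we can arrange that $(J^*,Y'_1,\dots,Y'_4)=(Y_0,\dots,Y_4)$ except with probability $O^*(\varepsilon)$. Part (a) treats all spaces of the main lot alike, so given $J^*$, the empty spaces at the $T_1$th overflow form a uniformly random subset of that size. Their blocks can therefore be matched with independent uniform labels, except with probability at most $D^2/n$.

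Each rule uses a uniformly random ordering of $\ell\geq n/K$ spaces, at most $D$ of which are empty. The positions of the empty spaces can be matched with the numbers $\lceil\ell\xi\rceil$, where $\xi$ runs over their marks, except with probability at most $D^2K/n$. The real search and the ideal search then have the same outcome, unless the rule is rule 2 and some mark lies in $(z,z+K/n]$, which has probability at most $DK/n$. When the outcomes agree, the real excess is $n$ times the ideal excess plus $O(1)$.

There are at most $D$ searches, and $D^3K/n=O^*(\varepsilon)$. Hence there is an event $\mathcal{B}'\subseteq\mathcal{B}$ of probability $1-O^*(\varepsilon^{1/2})$ on which all outcomes agree, and on which $X$ is $n$ times the total excess of the timed procedure, plus $O(D)$.

In all cases $|X|$ is at most $n+1$ times the number of active cars. By \eqref{eq:R}, this number is at most
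$$ \sum_{s=1}^4\#\{t\in(T_s,T_5]: t\text{ has type }s\}+2K+J^*, $$
which has second moment $O^*(1)$. The total excess of the timed procedure also has second moment $O^*(1)$. The Cauchy--Schwarz inequality, applied on the complement of $\mathcal{B}'$, now gives the formula for $\E X$.

\smallskip
\emph{The annex.} Suppose that $\mathcal{B}'$ holds and that the timed procedure ends with at least $u/2$ vacancies. After the $T_5$th overflow car has parked, the main lot has between $u/2$ and $D$ empty spaces, and the annex has at most $2K+D\leq 2D$. The annex was not full before that car arrived, since it has more than $T_5$ spaces. All later overflow cars have type $0$, so they park in the annex as long as it has room. The probability that some car parks in part (a) before the annex is full is thus at most $2D\cdot\theta D=O(\varepsilon)$. The bound on $\pp(\mathcal{A})$ follows from Proposition~\ref{prop:neg}.
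\qed
\end{pf}

\begin{pfsim}
First let $N=M$. Only overflow cars probe the annex, and each of them probes at most $S+K$ distinct spaces there. By \eqref{eq:sizes} and \eqref{eq:R}, the expected number of these probes is $O^*(M^{2/3}\log^2M)=O^*(M\varepsilon)$.

For the main lot we use \eqref{eq:tele}. The first sum on its right-hand side is at most $MU_M$, by \eqref{eq:U}. A car reaches part (d) only when the annex is full, and then the main lot has an empty space. Hence the searches in part (d) have expected excess $0$. The searches in part (b) contribute $\E X$. By Lemma~\ref{lem:sample}, applied to each car in turn, the searches in part (a) contribute at most
$$ n\theta\ \E\sum_{t=1}^R\frac1{J_t+1}
\ \leq\ n\theta\left(\sum_{t=1}^{T_1}\Big(2\theta q^{-t}+\frac2n\Big)+T_5-T_1+2K+\E J^*\right), $$
where we have used \eqref{eq:R} and \eqref{eq:inv}. Since $\sum_{t=1}^{T_1}\theta q^{-t}\leq q^{-T_1}<1/(q\mu\theta)$, this is at most $n(2/\mu+O^*(\varepsilon))$.

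Adding these contributions, and using Lemma~\ref{lem:couple} and $M-n=O^*(M\varepsilon)$, we get
\begin{equation}\label{eq:full}
MC_M\leq MU_M+M\Big(\ce+\frac2\mu+O^*(\varepsilon^{1/4})\Big)=MU_M+M\left(\ce+O(b^{-39})\right).
\end{equation}

Now let $1\leq M-N\leq u/2$. On the event $\mathcal{A}$, the annex is full after $N$ cars have parked. Condition on any state after $N$ cars in which the annex is full. Each later car has type $0$ with probability at least $1-4\varepsilon$. After repetitions are deleted, the list of such a car induces a uniformly random ordering of the main lot, because its distribution is invariant under all permutations of the main lot. Hence by Proposition~\ref{prop:circle}, the expected number of probes made by the last $M-N$ cars satisfies
$$ MC_M-NC_N\ \geq\ \pp(\mathcal{A})\,(1-4\varepsilon)\sum_{j=1}^{M-N}\frac{n+1}{j+1}. $$
Since $\sum_{j=1}^{M-N}1/(j+1)\leq u$, Lemma~\ref{lem:couple} and \eqref{eq:U} show that the right-hand side is at least
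$$ MU_M-NU_N-M\left(O(ue^{-b/400})+O^*(\varepsilon^{1/2})\right). $$
The last term is $M\cdot O(b^{-39})$. Subtracting from \eqref{eq:full} proves the proposition, and with it Theorem~\ref{thm:main}.
\qed
\end{pfsim}

\medskip
\textsc{Note.} We have made no attempt to optimize the constants. Our $c$ is very small and our $M_0$ very large, and we do not know the least $M$ for which \eqref{eq:ullman} fails. Three further questions remain.
\begin{itemize}
\item Is $U_M-C_M$ bounded above, over all $M$ and all schemes?
\item Can \eqref{eq:ullman} fail for arbitrarily large $M$ when $N/M$ is bounded away from $1$? In this range Yao's theorem leaves room only for a saving of $o(1)$.
\item Our scheme is invariant under a simultaneous rotation of the blocks and the flags, but it treats the annex quite differently from the main lot. Does \eqref{eq:ullman} hold for schemes that, like the original one of Konheim and Weiss, are invariant under a rotation of all $M$ spaces?
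\end{itemize}

\begin{thebibliography}{99}

\bibitem{aks} M. Ajtai, J. Koml\'os and E. Szemer\'edi, There is no fast single hashing algorithm, \emph{Inform. Process. Lett.} \textbf{7} (1978), 270--273.

\bibitem{fkk} M. Farach-Colton, A. Krapivin and W. Kuszmaul, Optimal bounds for open addressing without reordering, arXiv:2501.02305.

\bibitem{gpw} Y. Guo, S. Pettie and C. Wan, A sharp analysis of fixed offset hash tables, arXiv:2610.31363.

\bibitem{hu} Y. Hu, W. Kuszmaul, J. Liang, S. Walzer, H. Yu and R. Zhou, Quadratic probing insertions are $\epsilon^{-(1+o(1))}$ time, arXiv:2608.28512.

\bibitem{knuth} D. E. Knuth, \emph{The Art of Computer Programming}, vol.~3, \emph{Sorting and Searching}, second ed., Addison-Wesley, Reading, MA, 1998.

\bibitem{k-w} A. G. Konheim and B. Weiss, An occupancy discipline and applications, \emph{SIAM J. Appl. Math.} \textbf{14} (1966), 1266--1274.

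\bibitem{peterson} W. W. Peterson, Addressing for random-access storage, \emph{IBM J. Res. Develop.} \textbf{1} (1957), 130--146.

\bibitem{riordan} J. Riordan, Ballots and trees, \emph{J. Combin. Theory} \textbf{6} (1969), 408--411.

\bibitem{ec2} R. P. Stanley, \emph{Enumerative Combinatorics}, vol.~2, Cambridge University Press, Cambridge, 1999.

\bibitem{s-w} R. P. Stanley and Y. Wang, Some aspects of $(r,k)$-parking functions, \emph{J. Combin. Theory Ser. A} \textbf{159} (2018), 54--78.

\bibitem{ullman} J. D. Ullman, A note on the efficiency of hashing functions, \emph{J. ACM} \textbf{19} (1972), 569--575.

\bibitem{yao} A. C. Yao, Uniform hashing is optimal, \emph{J. ACM} \textbf{32} (1985), 687--693.

\end{thebibliography}

\end{document}
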